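\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Appleton's solitons are singularity models]{Appleton's steady Ricci solitons are singularity models of closed Ricci flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Appleton constructed non-collapsed steady gradient Ricci solitons on complex line bundles of large degree over K\"ahler-Einstein manifolds of positive scalar curvature, and conjectured that all of them model singularities of the Ricci flow. We prove this conjecture. For each of these solitons and each integer $N\geq3$ we construct a Ricci flow on a closed manifold whose curvature blows up at the rate $(T-t)^{-2+2/N}$ and whose blow-ups converge to the soliton. In four dimensions this gives infinitely many steady singularity models on each of $S^2\times S^2$ and $\CP^2\#\overline{\CP^2}$. The main ingredient is a rigidity theorem for ancient flows near the soliton, which rests on a factorization of the linearized soliton equation.
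\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we show that the steady gradient Ricci solitons
\begin{equation*}
\Ric+\nabla^2f=0
\end{equation*}
found by Appleton \cite{A17} appear in finite time singularities of the Ricci flow. By a \emph{singularity model} we mean a complete non-flat ancient flow that is a smooth pointed limit of parabolic blow-ups of a Ricci flow on a \emph{closed} manifold at a finite singular time.

Singularity models are non-collapsed by Perelman's theorem \cite{P02}. The main theorem of \cite{A17} provides steady solitons that meet this necessary condition, and that paper ends with two conjectures about them. The first says that they are unique within their ansatz. The second says that all of them are singularity models. We prove the second conjecture in every dimension, and with every blow-up rate $(T-t)^{-2+2/N}$, $N\ge3$.

\subsection{Some background on steady singularity models}
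Gu and Zhu \cite{GZ08} proved that Type II singularities occur on spheres. Angenent, Isenberg and Knopf \cite{AIK15} constructed rotationally symmetric degenerate neckpinches that are modeled on the Bryant soliton and blow up at the rates $(T-t)^{-2+2/N}$, $N\geq3$. For shrinking models see M\'aximo \cite{M14} and Stolarski \cite{S22}.

Appleton \cite{A19} produced Type II singularities on the non-compact manifolds $O(-k)\to\CP^1$, $k\geq2$. He identified the Eguchi-Hanson metric as a blow-up limit for $k=2$ and left the limits for $k\geq3$ open. His uniqueness conjecture was recently proved by Ribeiro and Tran \cite{RT26} in four dimensions and by Deng and Wang \cite{DW26} in general; Law \cite{L26} independently proved the uniqueness statement. Law also showed that the four-dimensional solitons are strictly linearly stable, which by Deruelle's work \cite{D15} makes them dynamically stable under exponentially decaying perturbations. Further non-collapsed solitons on line bundles are due to Chi \cite{C24}. These stability results concern flows on the non-compact manifold that exist for all time. To our knowledge none of Appleton's solitons was previously known to be a blow-up limit.

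\subsection{Singularities in four dimensions}
In four dimensions our result reads as follows.

\begin{thm}\label{thm-4d}
Let $k\geq3$ and $N\geq3$ be integers. Appleton's soliton on $O(-k)\to\CP^1$ is a singularity model of a $U(2)$-invariant Ricci flow whose maximal curvature is asymptotic to a positive multiple of $(T-t)^{-2+2/N}$. The flow lives on $S^2\times S^2$ if $k$ is even and on $\CP^2\#\overline{\CP^2}$ if $k$ is odd.
\end{thm}

Together with \cite{AIK15} and the classification in \cite{DW26}, the construction shows that Perelman's obstruction is the only one in cohomogeneity one.

\begin{cor}\label{cor-4d}
A complete, non-Ricci-flat, four-dimensional steady gradient Ricci soliton of cohomogeneity one is a singularity model if and only if it is non-collapsed.
\end{cor}

\subsection{Singularities on sphere bundles over K\"ahler-Einstein manifolds}
Let $(\hat M,\hat g)$ be a closed K\"ahler-Einstein manifold of complex dimension $n\ge1$ with $\Ric(\hat g)=2m\hat g$, where $m=n+1$. Write $c_1(\hat M)=p\eta$ with $p\in\mathbb N$ and $\eta$ a primitive integral class. Let $L_k$ be the total space of the line bundle with Chern class $-k\eta$. Let $M_k$ be the double of its disc bundle. This is an $S^2$-bundle over $\hat M$ with two zero sections.

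We call a metric on $L_k$ or $M_k$ \emph{radial} if away from the zero sections it has the form
\begin{equation}\label{metric}
g=ds^2+a(s)^2\sigma^2+b(s)^2\hat g .
\end{equation}
Here $s$ is the distance from a zero section, and $\sigma$ is a connection form on the circle bundle with $d\sigma$ equal to $-2$ times the K\"ahler form. Smoothness at $s=0$ means that $a$ is odd, $b$ is even and positive, and $a_s(0)=mk/p$. For $k>p$, Appleton \cite{A17} constructed a complete non-collapsed radial steady soliton $(L_k,g_*,f)$. We scale it so that $|\nabla f|\to2n$ at infinity.

\begin{thm}\label{main-thm}
Let $k>p$ and let $N\geq3$ be an integer. There is a radial Ricci flow $g(t)$, $t\in[0,T)$, $T<\infty$, on $M_k$ with the following properties, where $\lambda(t)=(2nN(T-t))^{1-1/N}$.
\begin{enumerate}
\item For every point $y$ of a zero section, the pointed flows
\[
\big(M_k,\ \lambda(t')^{-2}g(t'+\lambda(t')^2t),\ y\big)
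\]
converge smoothly as $t'\to T$ to the eternal flow generated by $g_*$.
\item $\lambda(t)^2\max|\Rm_{g(t)}|\to\max|\Rm_{g_*}|$ as $t\to T$. In particular the singularity is of Type II, with rate $(T-t)^{-2+2/N}$.
\item If $N$ is even, the diameter tends to zero. If $N$ is odd, the curvature stays bounded on a non-empty open set.
\end{enumerate}
\end{thm}

Theorem \ref{thm-4d} is the case $\hat M=\CP^1$, where $p=2$.

\subsection{Outline of the proof}
We attach the soliton to a thin neck whose squared radius is perturbed by a heat polynomial of degree $N$. The neck is controlled by barriers, and finitely many unstable modes are removed by a topological shooting argument. This scheme is that of Angenent and Vel\'azquez \cite{AV97} and of \cite{AIK15}.

In \cite{AIK15} the flow reduces to a scalar equation, and the tip is trapped between barriers as well. For the metrics (\ref{metric}) the flow is a coupled system, and we have no comparison principle near the zero section. We replace it by a rigidity theorem for ancient flows (Theorem \ref{thm-rigid}). Its proof uses that the linearized flow equals $-\cZ^*\cZ$ modulo diffeomorphisms, for a first order operator $\cZ$ (Theorem \ref{thm-factor}). The factorization is Jacobi's classical transformation of a second variation, applied to the soliton equation viewed as a mechanical system as in \cite{BDW16}. The point is that Jacobi's condition holds, and we deduce this from the concavity of $f$. The proof of Theorem \ref{main-thm} uses neither the uniqueness nor the stability results quoted above.

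\section{Ricci flow equations}

The Ricci flow on $M_k$ preserves radial metrics; see Appendix A. We write
\[
Q=\frac ab,\qquad \rho=\log Q,\qquad v=\frac{a^2}2,\qquad \ell=v_s,
\]
and $\phi=(\alpha,\beta)=(\log a,\log b)$, $u=\phi_s$. Equip $\R^2$ with the inner product $\ip{\xi}{\xi'}=\xi_1\xi_1'+2n\xi_2\xi_2'$ and put $\one=(1,1)$. Let $U'$ and $U''$ be the gradient and Hessian of
\[
U(\phi)=\frac{4nm}{b^2}-\frac{2na^2}{b^4},\qquad\text{so that}\qquad \tfrac12U'=-\frac{(2nQ^2,\ 2m-2Q^2)}{b^2}.
\]

The curvature is computed in \cite[Appendix A]{A17}, in an orthonormal frame consisting of $e_0=\partial_s$, a vertical vector $e_1$, and horizontal vectors. This frame is parallel along radial geodesics. We need the following facts.
\begin{itemize}
\item The radial sectional curvatures are $-a_{ss}/a$ and $-b_{ss}/b$.
\item A horizontal complex line has curvature $(\hat K-b_s^2-3Q^2)/b^2$, where $\hat K$ is its curvature in $\hat M$.
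\item The components of $b^2\Rm$ are polynomials in $Q$, $bu$ and $b^2u_s$ with bounded coefficients.
\item $\Ric(e_0,e_0)=-\ip\one{u_s}-|u|^2$, and the vertical and horizontal eigenvalues of $\Ric$ form the vector $-u_s-\ip\one uu-\frac12U'$.
\end{itemize}
Hence for a radial vector field $z\partial_s$ the equation $\partial_tg=-2\Ric-\cL_{z\partial_s}g$ reads
\begin{equation}\label{flow}
\phi_t=u_s+\Sigma u+\tfrac12U',\qquad \partial_t(ds)=(\Sigma_s+|u|^2)\,ds,\qquad \Sigma=\ip\one u-z.
\end{equation}

\begin{lem}\label{lem-evol}
Let $\Box=\partial_t-\Delta$ along a radial Ricci flow. Every radial function $F$ satisfies $\Box(F_s)=(\Box F)_s-|u|^2F_s$. Moreover
\begin{align}
\Box v&=-2nQ^4-\frac{\ell^2}v,\label{v-eqn}\\
\Box\rho&=-\frac qv\,\rho,\qquad q=\frac{mQ^2(Q^2-1)}{\rho},\label{rho-eqn}\\
\Box\ell&=-\frac{2\ell\ell_s}v+\frac{\ell^3}{v^2}-|u|^2\ell-2n(Q^4)_s.\label{l-eqn}
\end{align}
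Here $q>0$, $q\to2m$ as $\rho\to0$, and $u=(\ell/2v,\ \ell/2v-\rho_s)$.
\end{lem}
\begin{proof}
The commutation formula follows from $\Delta F=F_{ss}+\ip\one uF_s$ and $[\partial_t,\partial_s]=\Ric(e_0,e_0)\partial_s$. Equation (\ref{flow}) with $z=0$ says that $\Box\phi=\frac12U'$. This gives (\ref{v-eqn}) and (\ref{rho-eqn}), and differentiating (\ref{v-eqn}) gives (\ref{l-eqn}).
\end{proof}

\begin{lem}\label{lem-shi}
Consider a complete radial Ricci flow with $b^2|\Rm|\le\Lambda$. Suppose that it is ancient, or that $b^{2+i}|\nabla^i\Rm|\le C_i^0$ for all $i$ at the initial time. Then
\[
Q+|b_s|+|\partial_tb^2|\le C,\qquad b^{2+i}|\nabla^i\Rm|\le C_i,\qquad b^i|\partial_s^i\phi|\le C_i(1+b|\alpha_s|)^i
\]
for $i\ge1$, with constants that depend only on $\hat g$, $\Lambda$ and the $C_i^0$.
\end{lem}
\begin{proof}
The curvature of horizontal complex lines bounds $Q$ and $b_s$, and the Ricci curvature bounds $\partial_tb^2$. So $b$ varies by a bounded factor on backward parabolic balls of radius $cb$. Shi's local estimates, in the version with initial derivative bounds \cite[Chapter 14]{Ch08}, give the second estimate. The third follows by differentiating $\alpha_{ss}=a_{ss}/a-\alpha_s^2$ and $\beta_{ss}=b_{ss}/b-\beta_s^2$.
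\end{proof}

By \emph{interpolation} we mean the following consequence of the Gagliardo-Nirenberg inequalities. If all derivatives of $F$ satisfy given bounds on a unit interval, or on a unit ball of bounded geometry, then
\[
\|F\|_{C^i}\le C_{i,\theta}\|F\|_{L^2}^{1-\theta}\qquad\text{for all }i\text{ and }\theta\in(0,1).
\]

If $a_s>0$ near a zero section, we may use $a$ as the polar radius in the fibers of $L_k$. We call the resulting metric $\ell^{-2}dv^2+2v\sigma^2+b^2\hat g$ the \emph{normal form}. The normal forms of a Ricci flow solve
\begin{equation}\label{normal-flow}
\partial_tg=-2\Ric-\cL_Wg,\qquad W=-\Ric(e_1,e_1)\,a\partial_a .
\end{equation}
By (\ref{v-eqn}), in the coordinates $(v,t)$ we have $\Box=\partial_t-\ell^2\partial_v^2-(2nQ^4+\ell^2/v)\partial_v$. Thus, wherever $v\ge1$ and $\ell,\ell_v,\rho,\rho_s$ are bounded,
\begin{equation}\label{l-normal}
\ell_t=\ell^2\ell_{vv}+\Big(2n-\frac{\ell^2}v\Big)\ell_v+\frac{3-2n}4\,\frac{\ell^3}{v^2}+O(|\rho|+|\rho_s|).
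\end{equation}

\section{Asymptotics of the soliton}

In this section and the next all quantities refer to $g_*$. Later we mark them with a star and regard them as functions of $v$. We use the following facts from \cite[Sections 3--7]{A17}, most of which are also collected in \cite[Section 2.2]{L26}:
\begin{equation}\label{facts}
\begin{gathered}
0<Q<1,\qquad a_s,\ b_s,\ Q_s>0,\qquad f_s,\ f_{ss}<0\qquad\text{for }s>0,\\
Q\to1,\qquad f_s\to-2n,\qquad v/s\to1\qquad\text{as }s\to\infty.
\end{gathered}
\end{equation}
The soliton is a stationary solution of (\ref{normal-flow}) with $W=\nabla f$. Put $\Sigma=\ip\one u-f_s$ and $w=e^{-f}ab^{2n}$. Then
\begin{equation}\label{soliton}
u_s+\Sigma u+\tfrac12U'=0,\qquad\Sigma_s=-|u|^2,\qquad w_s=\Sigma w.
\end{equation}

\begin{lem}\label{lem-asymp}
As $s\to\infty$ we have $\Sigma\to2n$ and $\partial_v^i(\ell-1)=O(v^{-1-i})$ for all $i\geq0$. The function $\rho$ and all its derivatives are $O(e^{-\gamma s})$ for every $\gamma<2n$.
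\end{lem}
\begin{proof}
Since $\Sigma\geq-f_s$ and $U'\to0$, equation (\ref{soliton}) gives $u\to0$. Hence $\Sigma\to2n$ and $w=e^{(2n+o(1))s}$. Next, (\ref{soliton}) gives
\[
\ell_s=2nQ^4+(f_s+\alpha_s-2n\beta_s)\ell,\qquad (w\rho_s)_s=-2m(1-Q^2)b^{-2}w<0.
\]
The first equation shows that $\ell\to1$. The second shows that $0<\rho_s\le C/w$ for $s\ge1$, so $\rho_s$ and $\rho$ decay as claimed. Differentiating these equations and (\ref{soliton}) bounds all derivatives of $\ell$ and gives the decay of all derivatives of $\rho$.

Finally, differentiate the stationary equation (\ref{l-normal}) $i-1$ times. By induction on $i\ge1$, the function $y=\partial_v^i\ell$ satisfies $y_v=-(2n+o(1))y+O(v^{-1-i})$, and so $y=O(v^{-1-i})$. Integrating the case $i=1$ gives the case $i=0$.
\end{proof}

Consequently $b^{2+i}|\nabla^i\Rm|$ is bounded for every $i$, and $bu$, $b^2u_s$ and $\rho$ tend to zero. Being non-collapsed, $g_*$ has bounded geometry. We fix
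\[
\Lambda=4\sup b_*^2|\Rm_{g_*}|.
\]
There is then a constant $\eta_0>0$ such that every radial metric satisfies
\begin{equation}\label{cylinder}
b^2|\Rm|\le\Lambda/3\qquad\text{wherever}\qquad|\rho|+b|u|+b^2|u_s|\le\eta_0 .
\end{equation}

\section{The linearized flow}

We identify a radial tensor $h=2\nu\,ds^2+2\xi_1a^2\sigma^2+2\xi_2b^2\hat g$ with the pair $(\nu,\xi)$. We write $\|\cdot\|$ for the norm of $L^2(w\,ds)$, with $|h|^2=\nu^2+|\xi|^2$. On tensors this is a constant multiple of the norm of $L^2(e^{-f}d\mathrm{vol})$. Let $\mathbb L$ be the linearization at $g_*$ of $g\mapsto-2\Ric(g)-\cL_{\nabla f}g$, with the vector field $\nabla f$ held fixed. The goal of this section is the following theorem.

\begin{thm}\label{thm-factor}
There are symmetric endomorphisms $B(s)$ of $\R^2$, $s>0$, such that $B+s^{-1}\mathrm{diag}(1,0)$ extends to a smooth odd function of $s$, $B\to0$ as $s\to\infty$, and the following holds. Define an operator and its formal adjoint in $L^2(w\,ds)$ by
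\[
\cZ h=\xi_s-B\xi-\nu u,\qquad\cZ^*Z=-\big(\ip uZ,\ Z_s+\Sigma Z+BZ\big).
\]
Then $\cZ(\cL_Yg_*)=0$ for every radial vector field $Y$. For every radial tensor $h$ there is a radial vector field $Y$ on $\{s>0\}$ with
\[
\mathbb Lh=-\cZ^*\cZ h+\cL_Yg_*.
\]
\end{thm}

Consider the Frenet frame of the plane curve $\phi$,
\[
\bt=\frac u{|u|},\qquad\bn=\frac{(-2n\beta_s,\alpha_s)}{\sqrt{2n}\,|u|},\qquad\bt_s=\omega\bn,\qquad\bn_s=-\omega\bt,
\]
and put $\kappa=|u|_s/|u|$. The vectors $\bt,\bn$ are smooth and even in $s$, with $\bt=(1,0)+O(s^2)$. The functions $\omega$, $\kappa+1/s$ and $\Sigma-1/s$ are smooth and odd. By (\ref{soliton}) and (\ref{facts}),
\begin{equation}\label{omega}
\omega=-\frac{\ip{U'}\bn}{2|u|}=\frac{2\sqrt{2n}}{b^2|u|^2}\big(m(1-Q^2)\alpha_s+nQ^2\rho_s\big)>0\qquad(s>0).
\end{equation}
By Lemma \ref{lem-asymp}, $\kappa\to0$ and $\omega=O(e^{-\gamma s})$ for every $\gamma<2n$. Define the Jacobi operator
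\[
\mathcal J=\partial_s^2+\Sigma\partial_s+3\omega^2+\tfrac12U''(\bn,\bn).
\]

\begin{lem}\label{lem-jacobi}
The smooth even solution of $\mathcal JJ=0$ with $J(0)=1$ is positive, and $J_s/J\to0$ as $s\to\infty$.
\end{lem}
\begin{proof}
We compare $J$ with the normal component of the scaling direction,
\[
J_0=\ip\one\bn=\sqrt{2n}\,\rho_s/|u|,
\]
which is positive on $[0,\infty)$. Differentiating (\ref{soliton}) gives
\begin{equation}\label{uss}
u_{ss}+\Sigma u_s+\tfrac12U''u=|u|^2u.
\end{equation}
The normal component of this equation is $\omega_s+(2\kappa+\Sigma)\omega+\frac12U''(\bt,\bn)=0$. Since $(J_0)_s=-\omega\ip\one\bt$ and $\ip\one\bt_s=\omega J_0$, we obtain
\[
\mathcal JJ_0=2\omega\big(\kappa\ip\one\bt+\omega J_0\big)+\tfrac12U''(\one,\bn).
\]
The bracket equals $\ip\one{u_s}/|u|$. The homogeneity $U(\phi+c\one)=e^{-2c}U(\phi)$ gives $U''\one=-2U'$, so the last term equals $2\omega|u|$ by (\ref{omega}). As $f_{ss}=\ip\one{u_s}+|u|^2$, we arrive at
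\begin{equation*}
\mathcal JJ_0=\frac{2\omega}{|u|}\,f_{ss}<0\qquad(s>0).
\end{equation*}
The Wronskian $w(J_sJ_0-J(J_0)_s)$ vanishes at $s=0$ and has derivative $-wJ\mathcal JJ_0$. It therefore increases as long as $J>0$. Hence $J/J_0$ increases and $J$ stays positive.

For $s\geq1$ the Wronskian is bounded below by a positive constant, while $J_0$ and $(J_0)_s$ are $O(e^{-\gamma s})$ for every $\gamma<2n$. Thus $J+|J_s|\geq c_\epsilon e^{-\epsilon s}$ for every $\epsilon>0$. The function $y=J_s/J$ is defined for all $s$ and satisfies
\[
y_s=-y(y+2n)+o(1)(1+|y|).
\]
So it tends to $0$ or to $-2n$. The lower bound on $J+|J_s|$ excludes $-2n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-factor}]
In the frame $(\bt,\bn)$ put
\[
B=\begin{pmatrix}\kappa&\omega\\ \omega&J_s/J\end{pmatrix}.
\]
The claims about $s\to0$ and $s\to\infty$ follow from the above. We have $Bu=u_s$, and we claim that
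\begin{equation}\label{riccati}
B_s+B^2+\Sigma B+\tfrac12U''=u\ip u{\cdot}.
\end{equation}
Both sides are symmetric, and they agree on $u$ by (\ref{uss}). The $(\bn,\bn)$ entries of $B_s$ and $B^2$ are $(J_s/J)_s+2\omega^2$ and $(J_s/J)^2+\omega^2$. So the $(\bn,\bn)$ entry of (\ref{riccati}) is the equation $\mathcal JJ=0$.

The tensor $\cL_{y\partial_s}g_*$ is the pair $(y_s,yu)$, and $\cZ$ annihilates it because $Bu=u_s$.

Now let $Z=\cZ h$. The variation of $u$ in the direction $h$ is $\pi=\xi_s-\nu u=Z+B\xi$. Let $\varsigma$ be the variation of $\Sigma$. Linearizing (\ref{flow}) and using $\Sigma_s=-|u|^2$, we find
\[
\mathbb Lh=\big(\varsigma_s+\nu|u|^2+2\ip u\pi,\ \ \pi_s-\nu u_s+\Sigma\pi+\varsigma u+\tfrac12U''\xi\big).
\]
Put $y=\varsigma+\ip u\xi$. Substituting $\pi=Z+B\xi$ and $\xi_s=\pi+\nu u$, and using (\ref{riccati}), turns this into
\[
\mathbb Lh=\big(\ip uZ+y_s,\ \ Z_s+\Sigma Z+BZ+yu\big).\qedhere
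\]
\end{proof}

\section{Rigidity of ancient flows near the soliton}

We measure the distance of a metric in normal form from $g_*$ by the function
\[
d=|\ell/\ell_*-1|+|b/b_*-1|
\]
of $v$, which is continuous up to $v=0$. In this section we prove the following theorem.

\begin{thm}\label{thm-rigid}
For all $A,K_0\geq1$ there are $K_1,\delta_1>0$ with the following property. Let $g(t)$, $t\le0$, be a complete radial Ricci flow on $L_k$ with $a_s>0$, $b^2|\Rm|\le\Lambda$, $d\le\frac12$ and
\begin{equation}\label{end}
|\ell-1|\le A/v,\qquad|\rho|\le v^{-4}\qquad\text{for }v\geq K_0 .
\end{equation}
If $d\le\delta_1$ for $v\le K_1$ and all $t\le0$, then the normal form of $g(t)$ is $g_*$ for all $t$.
\end{thm}

We put $g(t)$ in normal form and set $h=g-g_*=(\nu,\xi)$, so that $\xi_1=0$. Norms and the coordinate $s$ refer to $g_*$, unless we say otherwise. Constants in this section do not depend on the flow, on $t$, or on $K_1,\delta_1$.

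\begin{lem}\label{lem-bounds}
All covariant derivatives of $h$ are bounded. The proof is local in $v$ and uses only $d\le\frac12$ and the estimates of Lemma \ref{lem-shi}.
\end{lem}
\begin{proof}
In this proof $s$ is the arclength of $g$. For $v\geq1$, Lemma \ref{lem-shi} and the identity $\ell_s=a_s^2+aa_{ss}$ bound all derivatives of $\ell$ and $\rho$. This suffices, because $2\nu=\ell_*^2/\ell^2-1$ and $2\xi_2=e^{2(\rho_*-\rho)}-1$.

For $v\le1$, follow a radial geodesic through the zero section. The odd function $a$ and the even function $b$ solve Jacobi equations in $s$ whose coefficients have bounded derivatives of all orders. Since $a_s\geq c$, the functions $a_s$ and $b$ are even functions of $a$ with bounded derivatives. By Whitney's lemma they are functions of $v$ with bounded derivatives. As $a_s=mk/p$ at $v=0$ for both metrics, $h=F_1(v)\,dv^2+F_2(v)\hat g$, where $F_1$ and $F_2$ have bounded derivatives.
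\end{proof}

\begin{lem}\label{lem-decay}
For every $\gamma<2n$ and every $i$ we have $|\nabla^ih|\le C_{i,\gamma}e^{-\gamma s}$.
\end{lem}
\begin{proof}
Fix $\gamma\in(0,2n)$. Suppose that $|F|\le C/v$ and
\[
F_t=\mathsf aF_{vv}+\mathsf bF_v+\mathsf cF+O(e^{-\gamma v}),
\]
where $\mathsf a\to1$, $\mathsf b\to2n$ and $\mathsf c\le Cv^{-2}$ as $v\to\infty$, uniformly in $t\le0$. We claim that $|F|\le Ce^{-\gamma v}$.

There are $K_2,\epsilon>0$ such that on $\{v\geq K_2\}$ both $v^{-1/2}$ and $e^{-\gamma v-\epsilon t}$ are supersolutions of the homogeneous equation. Let $\epsilon'>0$. On $[K_2,K_3]\times[t_1,0]$ compare $\pm F$ with
\[
\epsilon'v^{-1/2}+C'e^{-\gamma v}+C''e^{-\gamma v-\epsilon(t-t_1)}.
\]
Here $C'$ absorbs the source and the values at $v=K_2$. The number $K_3$ is large in terms of $\epsilon'$, and $C''=C''(K_3)$ absorbs the values at $t=t_1$. Letting $t_1\to-\infty$, $K_3\to\infty$ and $\epsilon'\to0$ in this order proves the claim.

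By (\ref{rho-eqn}) and (\ref{end}) the claim applies to $F=\rho$, for every $\gamma<2n$. By interpolation the derivatives of $\rho$ decay at every such rate too. Subtracting (\ref{l-normal}) for $g$ and $g_*$ and using Lemma \ref{lem-asymp}, we see that the claim also applies to $F=\ell-\ell_*$. Since $v/s\to1$, one more interpolation finishes the proof.
\end{proof}

Let $Z=\cZ h$. Since $\xi_1=0$ and $\nu=O(s^2)$, the function $Z$ is smooth and odd in $s$. Hence $\cZ^*Z$ is bounded near $s=0$. Together with $w=O(s)$ and Lemma \ref{lem-decay}, this justifies the integrations by parts below.

\begin{lem}\label{lem-coercive}
We have $\|h\|\le C\|Z\|^{7/8}$ and $\|\cZ^*Z\|\geq c\|Z\|^{9/8}$.
\end{lem}
\begin{proof}
Let $\xi_\bn=\ip\xi\bn$. By the definition of $B$,
\[
\ip Z\bn=J\,(\xi_\bn/J)_s .
\]
Because $\xi_1=0$ and $\alpha_s>\beta_s>0$, we have $|\xi|\le C|\xi_\bn|$. Since $J=e^{o(s)}$, we may integrate from infinity and obtain
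\[
|\xi(s)|\le C\|Z\|\,J(s)\Big(\int_s^\infty\frac{ds'}{J^2w}\Big)^{1/2}.
\]
The right side is $O(|\log s|^{1/2})\|Z\|$ as $s\to0$, and at most $e^{-(n-o(1))s}\|Z\|$ as $s\to\infty$. The first component of $Z$ is $-(B\xi)_1-\nu\alpha_s$. Since $\xi_1=0$, this gives $|\nu|\le C(1+s)(|Z|+|\xi|)$. Hence $\|e^{-ns/14}h\|\le C\|Z\|$.

Lemma \ref{lem-decay} gives $\|e^{ns/2}h\|\le C$, and the first inequality follows from H\"older's inequality. The second follows from the first and $\|Z\|^2\le\|h\|\,\|\cZ^*Z\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-rigid}]
Put $Y=W-\nabla f$. By (\ref{normal-flow}),
\[
\partial_th=\mathbb Lh-\cL_Yg_*+\cN,
\]
where $\cN$ is the sum of $-\cL_Yh$ and the nonlinear part of $-2\Ric(g_*+h)$. The vector fields $e_1$ and $a\partial_a$ are the same for both metrics, and $e_1$ is parallel in the radial direction. Therefore $|Y|+|\nabla Y|\le C(1+s)|h|_{C^3}$, and
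\[
|\cN|\le C(1+s)|h|_{C^3}^2 .
\]
Interpolation on unit balls gives $|h|_{C^3}\le C(e^{f/2}\|h\|)^{3/4}$. Since $(1+s)^2e^{3f/2}w$ is integrable,
\[
\|\cN\|\le C\|h\|^{3/2}\le C\|Z\|^{21/16}.
\]
By Theorem \ref{thm-factor} we have $Z_t=\cZ(-\cZ^*Z+\cN)$. Thus
\[
\frac d{dt}\|Z\|^2\le-\|\cZ^*Z\|^2+\|\cN\|^2\le-c\|Z\|^{9/4}+C\|Z\|^{21/8}.
\]
By Lemma \ref{lem-decay} and interpolation, $\sup_t\|Z\|$ is as small as we wish if $K_1$ is large and $\delta_1$ is small. Then $\frac d{dt}\|Z\|^2\le-\frac c2\|Z\|^{9/4}$ for all $t\le0$. A non-zero solution of this inequality blows up in finite backward time. Hence $Z=0$, and $h=0$ by Lemma \ref{lem-coercive}.
\end{proof}

\section{Admissible flows and initial data}

Fix $N\geq3$. We shift time so that the singularity will occur at $t=0$, and we write $\tau=-t$. All flows below are radial flows on $M_k$ that start at $t_0=-\tau_0$ and are invariant under the reflection exchanging the zero sections. We call the fixed hypersurface of the reflection the equator, and we describe only the half of $M_k$ on which $s$ is the distance to the nearer zero section.

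Let $x$ be an arclength coordinate with $x_s=-1$, normalized by $\Box x=0$ on $\{x=0\}$. This is an ODE for the position of the hypersurface $\{x=0\}$, whose initial position is specified below. For even $N$ it will be the equator. By Lemma \ref{lem-evol}, in the coordinates $(x,t)$,
\begin{equation}\label{box-x}
\Box=\partial_t+V\partial_x-\partial_x^2,\qquad V=\int_0^x|u|^2\,dx .
\end{equation}

Let $H_i=e^{t\partial_x^2}x^i$ be the heat polynomials. Our model for the neck is
\[
\bar v=2n\tau-H_N/N,\qquad\text{which solves}\qquad\bar v_t=\bar v_{xx}-2n.
\]
We write
\begin{gather*}
X=(2nN\tau)^{1/N},\qquad\lambda=X^{N-1},\qquad r=\sqrt{x^2+\tau},\qquad\zeta=r^{2N-2}/v,\\
E=v-\bar v,\qquad\tilde\rho=\tau^{-m/n}\rho,\qquad j=m/n-1/8.
\end{gather*}
Note that $H_i=x^i+O(\tau r^{i-2})$ and $\lambda^2=2nN\tau X^{N-2}\ll\tau$. The model vanishes near $x=X$, with slope close to $-\lambda$.

Let $I=\{0,1,\dots,N\}$ if $N$ is odd and $I=\{0,2,\dots,N\}$ if $N$ is even. Define $c_i(t)$ and $d_i(t)$, $i\in I$, by requiring that $\sum c_iH_i$ and $\sum d_iH_i$ be the Taylor polynomials of degree $N$ of $E$ and $\tilde\rho$ at $x=0$. The unstable modes are
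\begin{equation}\label{modes}
\bm(t)=\big(\tau^{(i-N)/2-1/4}c_i,\ \tau^{(i-N)/2-1/8}d_i\big)_{i\in I}\in\R^{2|I|}.
\end{equation}

We will choose large constants $A,K_0,\Gamma,K$ and small constants $\delta,x_0,\mu,\tau_0$, in this order. By Lemma \ref{lem-asymp} we can require that
\begin{equation}\label{K0}
|\ell_*-1|\le\frac A{8v}\le\frac12,\qquad|\rho_*|\le\frac1{8v^4}\qquad\text{for }v\geq K_0.
\end{equation}
We also require $K\geq\max(K_0,K_1)$ and $\delta\le\min(\delta_1,K^{-4}/16)$, with $K_1,\delta_1$ as in Theorem \ref{thm-rigid}. Put $x_-=0$ if $N$ is even and $x_-=-x_0$ if $N$ is odd.

\begin{definition}
The flow is \emph{admissible} at a time $t<0$ if the following hold.
\begin{enumerate}
\item[(A1)] $b^2|\Rm|\le\Lambda$ on $M_k$.
\item[(A2)] There is an $x_K>0$ such that $v>K\lambda^2$ on $[x_-,x_K)$ and $v(x_K)=K\lambda^2$. On the \emph{cap} $\{x\geq x_K\}$ we have $a_s>0$, and $\lambda^{-2}g(t)$ satisfies $d\le\delta$.
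\item[(A3)] On the \emph{neck} $\{x_-\le x\le x_K\}$,
\[
|E_x|\le\Psi:=r^{N-1}(r^{1/2}+A\zeta),\qquad|\rho|\le\Xi:=r^{N+1/2}v^j+\zeta^4 .
\]
\item[(A4)] $|\bm|\le\mu$.
\end{enumerate}
For odd $N$ we call the remaining part $\{x\le-x_0\}$ the \emph{body}.
\end{definition}

From now on $C,c,C_i$ depend only on $g_*$, $N$ and a fixed cutoff function $\chi$. We take $0\le\chi\le1$, with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. The symbols $O$ and $o$ refer to $\tau\to0$. They are uniform in the flow and in $\tau_0\geq\tau$, but may depend on the other constants.

We now define the initial metrics, evaluating everything at $\tau=\tau_0$. Given $|\bm_0|\le\mu$, determine $c_i,d_i$ from (\ref{modes}). Put
\[
P=\bar v+\sum c_iH_i,\qquad v_1=\tau_0X^{3/4},
\]
so that $\lambda^2\ll v_1\ll\tau_0$. On $[0,2X]$ we have $P=2n\tau_0-x^N/N+O(v_1)$ and $-P_x=x^{N-1}+O(\lambda X^{3/4})$. So on the part of this interval where $0\le P\le3v_1$,
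\begin{equation}\label{glue}
x=X(1+O(X^{3/4})),\qquad-P_x=\lambda(1+O(X^{3/4})).
\end{equation}
There we may regard $-P_x$ as a function $\ell_P$ of the value of $P$. The initial metric is defined as follows.
\begin{itemize}
\item From $x=2x_-$ up to the point of $[0,2X]$ where $P=2v_1$, we set
\[
v=P,\qquad \rho=\chi(4|x|/X)\,\tau_0^{m/n}\sum d_iH_i.
\]
\item Beyond this point we use the normal form, with $\chi=\chi(v/v_1)$ and
\[
\ell=\chi\,\lambda\ell_*(v/\lambda^2)+(1-\chi)\ell_P(v),\qquad\rho=\chi\,\rho_*(v/\lambda^2).
\]
\item For even $N$ the equator is at $x=0$. For odd $N$ it is at $x=-5x_0$, and on $[-5x_0,-2x_0]$ we set $\rho=0$ and $v=\chi P+(1-\chi)x_0^N$, with $\chi=\chi(|x|/2x_0)$.
\end{itemize}

\begin{lem}\label{lem-initial}
These metrics depend smoothly on $\bm_0$, are admissible, and have $\bm(t_0)=\bm_0$. They satisfy $b^2|\Rm|\le\Lambda/3$ and $b^{2+i}|\nabla^i\Rm|\le C_i$. On the neck,
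\[
|E_x|\le(C\mu+o(1))r^{N-1/2}+\frac A4\frac{|x|^{3N-3}}v,\qquad
|\rho|\le C\mu\,r^{N+1/2}v^j+\frac14\Big(\frac{x^{2N-2}}v\Big)^4 .
\]
\end{lem}
\begin{proof}
On the part $\{v\le v_1\}$ next to the zero section, the metric is exactly $\lambda^2g_*$. Elsewhere $\rho$ and the scale-invariant derivatives $v^{i/2-1}\partial_x^iv$ and $v^{i/2}\partial_x^i\rho$, $i\geq1$, are bounded by constants $C_i$, and each of them is small when $x_0$ and $\tau_0$ are small. This follows from the formulas above, Lemma \ref{lem-asymp} and $\lambda^2\ll v_1$. The curvature estimates follow from this and (\ref{cylinder}).

Where $v=P$, the last two estimates follow from $|H_i|\le Cr^i$ and $\tau_0\le r^2$, together with $v\geq c\tau_0$ for $|x|\le X/2$. The region $\{K\lambda^2\le v\le2v_1\}$ has length $O(v_1/\lambda)=O(X^{7/4})$, so the first half of (\ref{glue}) holds there too. Hence in this region
\[
|E_x|\le\lambda|\ell_*(v/\lambda^2)-1|+O(\lambda X^{3/4}),\qquad|\rho|\le|\rho_*(v/\lambda^2)|.
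\]
Now apply (\ref{K0}). Admissibility follows when $\mu$ and $\tau_0$ are small.
\end{proof}

\section{A priori estimates}

In this section we prove that the flow can lose admissibility only through the unstable modes.

\begin{thm}\label{thm-improve}
The constants can be chosen so that the following holds. Suppose that the flow starting from one of the above metrics is admissible on $[t_0,t_1]$. Then on this interval (A1)--(A3) hold with $\Lambda,\delta,\Psi,\Xi$ replaced by half their values. Moreover $\frac d{dt}|\bm|^2>0$ whenever $|\bm|=\mu$.
\end{thm}

Throughout the section the flow is admissible on $[t_0,t_1]$. Lemma \ref{lem-shi} applies to it, with constants that do not depend on $A,K_0,\dots,\tau_0$. We begin with the shape of the neck.

\begin{lem}\label{lem-shape}
On the neck the following hold.
\begin{enumerate}
\item $\zeta\le C(K^{-1}+x_0)$ and $|v_x|\le Cr^{N-1}$. Where $x^2\geq\Gamma\tau$ we have $\frac12|x|^{N-1}\le-v_x\le2|x|^{N-1}$.
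\item $v=2n\tau-x^N/N+o(\tau)$ for $|x|\le2X$, and $x_K=X(1+o(1))$.
\item $v\le C(\tau+|x|^N)$. For $x\le X/2$ we have $v\geq c(\tau+|x|^N)$.
\end{enumerate}
\end{lem}
\begin{proof}
By (A4), $|E(0,t)|\le C\tau^{N/2+1/4}$. For $0\le x\le\min(x_K,2X)$ we have $\zeta\le C/K$. So $\Psi$ is a small multiple of $r^{N-1}$ when $K\gg A$, and (1) holds on this interval if $\Gamma$ is large. In particular $v=2n\tau+O(\tau^{3/2})$ for $0\le x\le\sqrt{\Gamma\tau}$, and $v$ decreases afterwards. Integrating (A3) gives
\[
|E|\le O(X^{N+1/2})+O(\tau^{3/2})+CA\lambda^2\int_{\sqrt{\Gamma\tau}}^{\max(x,\sqrt{\Gamma\tau})}\frac{|v_x|}v\,dx=o(\tau),
\]
because the last integral is $O(|\log\tau|)$. This proves the formula in (2) on this interval. As $v>0$, it forces $x_K<2X$, and then $x_K=X(1+o(1))$. Statement (3) for $x\geq0$ follows.

Now let $N$ be odd and move from $x=0$ to the left. As long as $v$ stays within a factor $2$ of $2n\tau+|x|^N/N$, we have $\zeta\le Cr^{N-2}$. Hence $|E_x|\le CAr^{N-1/2}$, and
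\[
\big|v-2n\tau-|x|^N/N\big|\le C\tau r^{N-2}+CAr^{N+1/2}.
\]
For small $x_0$ and $\tau_0$ this improves the factor $2$. So these estimates hold on all of $[-x_0,0]$, and they imply (1)--(3) there.
\end{proof}

\begin{lem}\label{lem-deriv}
On the neck we have $b^2|\Rm|\le\Lambda/3$ and
\begin{gather}
|\rho_x|\le Cr^{N-1}(1+\zeta/v),\qquad|u|^2\le C\zeta/v,\label{u-bound}\\
0\le V/x\le C(X^{-2}+\zeta/v),\qquad r^{N-2}/v\le C(X^{-2}+\zeta/v).\label{V-bound}
\end{gather}
For $x\le X/2$ we have $\zeta/v\le CX^{-2}$.
\end{lem}
\begin{proof}
By Lemma \ref{lem-shape} and (A3), $|a_s|\le C\sqrt\zeta$ and $|\rho|$ are small. Every point of the neck lies in a subinterval of the neck of length $c\sqrt v$, and on it $v$, $r$ and $\Xi$ vary by bounded factors. We interpolate on this interval at the scale $\sqrt v$, using Lemma \ref{lem-shi}. First, $b|u|+b^2|u_s|$ is small, so (\ref{cylinder}) gives the curvature bound. Second, for a small fixed $\theta$,
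\[
|\rho_x|\le Cv^{-1/2}\,\Xi^{1-\theta}\le C\big(r^N+v^{-1/2}\zeta^3\big),
\]
since $j\geq7/8$. As $v^{-1/2}=r^{N-1}\zeta^{-1/2}/v$, this proves (\ref{u-bound}).

For $x\le X/2$, Lemma \ref{lem-shape}(3) bounds both $\zeta/v$ and $r^{N-2}/v$ by $CX^{-2}$, and (\ref{V-bound}) follows. For $x\geq X/2$ we have $r^{N-2}/v\le r^{-2}+\zeta/v$. Moreover,
\[
V\le\frac CX+C\int_{X/2}^x\frac{x^{N-1}|v_x|}{v^2}\,dx\le\frac CX+\frac{Cx^{N-1}}v .
\]
This proves (\ref{V-bound}) in the remaining case.
\end{proof}

Next we treat the cap. This is the only place where Theorem \ref{thm-rigid} is used.

\begin{lem}\label{lem-cap}
As $\tau\to0$, the normal form of $\lambda^{-2}g(t)$ near the zero section converges to $g_*$ in $C^\infty_{\mathrm{loc}}(L_k)$, uniformly over all flows that are admissible on $[t_0,t]$.
\end{lem}
\begin{proof}
Take a sequence of flows, with initial times $-\tau_{0,i}$, that are admissible up to times $-\tau_i\to0$. Put $\lambda_i=\lambda(\tau_i)$ and consider $\lambda_i^{-2}g_i(-\tau_i+\lambda_i^2t)$ for $t\le0$. Since $\lambda^2\ll\tau$, we have $\lambda/\lambda_i\to1$ on bounded intervals of rescaled time.

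Consider the part of the neck where $v/\lambda^2$ is bounded. By Lemma \ref{lem-shape} we have $x/X\to1$ there, so $-\bar v_x/\lambda\to1$ and $\zeta=\lambda^2/v+o(1)$. Thus (A3) says that the rescaled flows satisfy (\ref{end}) up to an error $o(1)$ on bounded subsets of $\{v\geq K\}$. On $\{K_0\le v\le K\}$ the estimates (\ref{end}) follow from (A2), (\ref{K0}) and $\delta\le K^{-4}/16$. As $K$ is large, we also get $d\le\frac12$ on every bounded set for large $i$.

By Lemmas \ref{lem-shi} and \ref{lem-bounds}, a subsequence converges smoothly to a complete solution of (\ref{normal-flow}) on $L_k$ with $b^2|\Rm|\le\Lambda$. Its vector field $W$ is bounded, so it is the normal form of a Ricci flow. If $(\tau_{0,i}-\tau_i)/\lambda_i^2\to\infty$, the limit is ancient, and it equals $g_*$ by Theorem \ref{thm-rigid}. Otherwise we pass to a subsequence along which this ratio converges. The limit then starts at a finite time from $g_*$, because $v_1/\lambda^2\to\infty$. Complete Ricci flows of bounded curvature are determined by their initial metrics \cite{CZ06}, so the limit again equals $g_*$.
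\end{proof}

\begin{lem}\label{lem-body}
Let $N$ be odd. For small $\tau_0$ we have $b^2|\Rm|\le\Lambda/2$ and $b^2\geq cx_0^N$ on the body. At $x=-x_0$, both $E_x$ and $\rho$ tend to zero as $\tau_0\to0$, uniformly in $t$.
\end{lem}
\begin{proof}
Let $M^0$ be the fixed set on which initially $x\le-x_0/2$. There $b^2\geq cx_0^N$ at time $t_0$. By Lemma \ref{lem-shi} this persists, and the curvature and its derivatives are bounded on $M^0$ independently of $\tau_0$. Hence $g(t)-g(t_0)\to0$ in $C^\infty(M^0)$ as $\tau_0\to0$.

By Lemma \ref{lem-deriv}, the hypersurface $\{x=-x_0\}$ moves with speed at most $|V|+C|u|\le CX^{-2}$. Since $N\geq3$, its total displacement is $O(\tau_0^{1-2/N})$. The lemma now follows from the form of the initial data.
\end{proof}

We turn to the region where $x$ is comparable to $\sqrt\tau$.

\begin{lem}\label{lem-parabolic}
For $x^2\le\Gamma\tau$ we have
\[
|E_x|\le(C_\Gamma\mu+o(1))\tau^{N/2-1/4},\qquad|\tilde\rho|\le(C_\Gamma\mu+o(1))\tau^{N/2+1/8}.
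\]
Moreover $\tau\frac d{dt}|\bm|^2\geq\frac14|\bm|^2-o(1)$.
\end{lem}
\begin{proof}
By Lemma \ref{lem-evol} and (\ref{box-x}),
\begin{align}
E_t-E_{xx}&=-Vv_x-v_x^2/v+2n(1-Q^4),\label{E-eqn}\\
\tilde\rho_t-\tilde\rho_{xx}&=-V\tilde\rho_x+\Big(\frac m{n\tau}-\frac qv\Big)\tilde\rho.\label{rt-eqn}
\end{align}
Take a sequence of flows that are admissible up to times $-\tau_i\to0$. For $t\le-1$ put
\[
E_i(y,t)=\tau_i^{-N/2-1/4}E(\sqrt{\tau_i}\,y,\tau_it),\qquad
\tilde\rho_i(y,t)=\tau_i^{-N/2-1/8}\tilde\rho(\sqrt{\tau_i}\,y,\tau_it).
\]
When $N$ is even these functions are even in $y$.

On compact sets of $(y,t)$ we have $v=2n\tau(1+o(1))$, $\zeta=O(\tau^{N-2})$, $V=O(\tau^{N-5/2})$ and $\rho=O(\tau^{N/2})$. So the right side of (\ref{E-eqn}) is $O(\tau^{N/2-1/2})$. Its $y$-derivatives are bounded by Lemma \ref{lem-shi}, and hence they are $O(\tau^{N/2-5/8})$ by interpolation. It follows that $(\partial_t-\partial_y^2)E_i\to0$ together with all $y$-derivatives. In the same way, the rescaled coefficients on the right of (\ref{rt-eqn}) tend to zero with all $y$-derivatives. By (A3) and (A4), on compact sets
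\[
|E_i|+|\tilde\rho_i|\le C(y^2+|t|)^{N/2+1/4}+o(1).
\]
Here we used $N-2>1/4$ and $4(N-2)>m/n+N/2+1/8$ to discard the terms containing $\zeta$.

By parabolic regularity, a subsequence converges with all $y$-derivatives to solutions of the heat equation that satisfy this growth bound. If the limits are ancient, they are polynomials of degree at most $N$ in $y$, by the Liouville theorem for the heat equation. If the rescaled initial times stay bounded, then on compact sets the initial data are such polynomials, with bounded coefficients. In that case the convergence holds up to the initial time, and the limits are again such polynomials, by uniqueness for the heat equation.

In both cases the coefficients of the limits at $t=-1$, in the basis of heat polynomials, are the entries of $\lim\bm(-\tau_i)$. This proves the first two estimates.

For the last one, let $\mathsf T$ denote the Taylor polynomial of degree $N$ at $x=0$. Then
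\[
\sum\dot c_iH_i=\mathsf T(E_t-E_{xx})+\mathsf T(E_{xx})-(\mathsf TE)_{xx}.
\]
The difference of the last two terms involves only the derivatives of $E$ of orders $N+1$ and $N+2$. So the right side tends to zero after rescaling. The same holds for $\tilde\rho$. Hence $\tau\dot\bm=D\bm+o(1)$, where by (\ref{modes}) the matrix $D$ is diagonal with entries at least $1/8$.
\end{proof}

The rest of the neck is controlled by barriers.

\begin{lem}\label{lem-barrier}
On the part $\Omega$ of the neck where $x^2\geq\Gamma\tau$, we have $|E_x|\le\Psi/2$ and $|\rho|\le\Xi/2$.
\end{lem}
\begin{proof}
Let $\cP=\Box+2(v_x/v)\partial_x$. By (\ref{l-eqn}) and (\ref{box-x}),
\[
\cP E_x=-(V+2v_x/v)\bar v_{xx}+v_x^3/v^2-|u|^2v_x-2n(Q^4)_x .
\]
By Lemmas \ref{lem-shape} and \ref{lem-deriv}, on $\Omega$ we therefore have
\begin{equation}\label{source}
|\cP E_x|\le C_*|x|^{N-1}(X^{-2}+\zeta/v),
\end{equation}
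where $C_*$ depends only on $g_*$, $N$ and $\chi$. This fixes $A$: we require $nA/4\geq C_*+1$ in addition to (\ref{K0}).

Let $F=|x|^ev^{-e'}$, with fixed exponents $e\geq0$ and $e'\in\R$. Using (\ref{v-eqn}) and $V/x\geq0$, we find that both $v\,\Box F/F$ and $v\,\cP F/F$ are at least
\begin{equation}\label{power}
2ne'Q^4-C\big(v/x^2+|x|^{N-2}+\zeta\big).
\end{equation}
By Lemma \ref{lem-shape}, the error term and $|Q-1|$ are as small as we wish when $\Gamma,K$ are large and $x_0,\tau_0$ are small.

We use the barriers
\[
\Theta=\frac12\Theta_1+\frac A2\Theta_2\le\frac\Psi2,\qquad
\Theta'=\frac12|x|^{N+1/2}v^j+\frac12\Big(\frac{x^{2N-2}}v\Big)^4\le\frac\Xi2,
\]
where
\[
\Theta_1=|x|^{N-1}\Big(|x|^{1/2}-\tfrac12(\Gamma\tau)^{1/4}\Big),\qquad\Theta_2=\frac{|x|^{3N-3}}v .
\]
Since $q$ is close to $2m$ and $2m-2nj=n/4$, estimate (\ref{power}) shows that $(\Box+q/v)\Theta'>0$. It also shows that $\cP\Theta_2\geq\frac n2|x|^{N-1}\zeta/v$. Next,
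\[
\partial_t\Theta_1=\tfrac18\Gamma^{1/4}\tau^{-3/4}|x|^{N-1},\qquad|\partial_x^2\Theta_1|\le C(\Gamma\tau)^{-3/4}|x|^{N-1}.
\]
For large $\Gamma$, these formulas and (\ref{V-bound}) give
\[
\cP\Theta_1\geq|x|^{N-1}\Big(\tfrac1{16}\tau^{-3/4}-C|x|^{1/2}(X^{-2}+\zeta/v)\Big).
\]
Because $N\geq3$, we have $X^{-2}=o(\tau^{-3/4})$. Comparing with (\ref{source}), we conclude that $\cP\Theta\geq|\cP E_x|$ on $\Omega$.

It remains to check $|E_x|\le\Theta$ and $|\rho|\le\Theta'$ on the parabolic boundary of $\Omega$. Note that $\Theta_1\geq\frac12|x|^{N-1/2}$.
\begin{itemize}
\item At $t=t_0$ this follows from Lemma \ref{lem-initial}, for small $\mu$ and $\tau_0$.
\item At $x^2=\Gamma\tau$ it follows from Lemma \ref{lem-parabolic}, for small $\mu$ and $\tau_0$.
\item At $x=x_K$, Lemma \ref{lem-cap} gives $E_x/\lambda\to1-\ell_*(K)$ and $\rho\to\rho_*(K)$. On the other hand $\Theta/\lambda\to A/(2K)$ and $\Theta'\to K^{-4}/2$. So it follows from (\ref{K0}).
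\item At $x=-x_0$, for odd $N$, it follows from Lemma \ref{lem-body}, because both barriers are bounded below there independently of $\tau_0$.
\end{itemize}
The maximum principle and (\ref{rho-eqn}) finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-improve}]
Take $\tau_0$ small. Condition (A1) is improved on the neck by Lemma \ref{lem-deriv}, on the cap by Lemma \ref{lem-cap}, and on the body by Lemma \ref{lem-body}. Condition (A2) is improved by Lemma \ref{lem-cap}. Condition (A3) is improved by Lemma \ref{lem-parabolic} for $x^2\le\Gamma\tau$, and by Lemma \ref{lem-barrier} elsewhere. The last assertion follows from Lemma \ref{lem-parabolic}.
\end{proof}

\section{Existence of the singular flows}

\begin{proof}[Proof of Theorem \ref{main-thm}]
For $\bm_0$ in the closed ball $\mathbb B\subset\R^{2|I|}$ of radius $\mu$, consider the flow starting from the metric of Lemma \ref{lem-initial}. Let $t_*(\bm_0)\in[t_0,0]$ be the supremum of the times $t$ such that the flow exists and is admissible on $[t_0,t]$. We claim that $t_*=0$ for some $\bm_0$.

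Suppose not. An admissible flow has $b\geq c\lambda$, so by (A1) each flow extends smoothly past $t_*<0$. By Lemma \ref{lem-shape}, the function $v$ crosses the level $K\lambda^2$ transversally at $x_K$, and it stays above this level on the rest of the neck. So $x_K$ depends continuously on $t$ and $\bm_0$, and the flow is still admissible at $t_*$.

By Theorem \ref{thm-improve}, conditions (A1)--(A3) hold strictly on $[t_0,t_*]$. They therefore persist for slightly later times and for nearby $\bm_0$. Hence $|\bm(t_*)|=\mu$. Since $|\bm|^2$ has positive derivative whenever it equals $\mu^2$, we have $|\bm|<\mu$ before $t_*$ and $|\bm|>\mu$ immediately afterwards. The Ricci flow depends continuously on its initial metric, so $t_*$ is continuous on $\mathbb B$. Moreover $t_*=t_0$ on $\partial\mathbb B$. Thus $\bm_0\mapsto\bm(t_*(\bm_0))$ is a retraction of $\mathbb B$ onto $\partial\mathbb B$, which is impossible.

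We have found a flow that is admissible on $[t_0,0)$. By Lemma \ref{lem-cap}, the normal forms of its rescalings converge to $g_*$, and the vector fields $W$ converge to $\nabla f$. Since $\lambda$ changes by a factor $1+o(1)$ over time intervals of length $O(\lambda^2)$, this proves (1).

For any $K'\geq K$ we have $\lambda^2|\Rm|\le C/K'$ on $\{v\geq K'\lambda^2\}$, by (A1). Together with (1) this proves (2).

If $N$ is even, the neck has length $O(X)$, its cross-sections have diameter $O(\sqrt\tau)$, and the caps have diameter $O(\lambda)$. If $N$ is odd, the curvature stays bounded near the equator by Lemma \ref{lem-body}. This proves (3). Finally, we translate time by $T=\tau_0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-4d}]
Singularity models are non-collapsed \cite{P02}. Conversely, by \cite[Theorem 1.1]{DW26} a non-collapsed soliton as in the statement is, up to scaling, one of the following: the Bryant soliton, Appleton's soliton on $O(-k)$ with $k\ge3$, or a free $\mathbb Z_2$-quotient of the latter. The first is a singularity model by \cite{AIK15}, and the second by Theorem \ref{thm-4d}.

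For the third, note that the scalar curvature of $g_*$ is strictly decreasing in $s$ \cite[Section 4]{A17}. So an isometry of $g_*$ preserves $s$, and it is induced by a diffeomorphism of the circle bundle. Since $Q$ is not constant, this diffeomorphism preserves $\sigma^2$ and $\hat g$ separately. The free involution therefore acts freely and isometrically on $(M_k,g(t))$. The quotient flow has the required singularity model.
\end{proof}

\section{Further questions}

Our flows are selected by shooting, and we make no claim about generic initial metrics. Since $N=3$ has the fewest unstable modes, it is natural to ask whether the singularity with rate $(T-t)^{-4/3}$ occurs in codimension one.

Appleton also conjectured in \cite{A19} that the same solitons are the blow-up limits of \emph{all} the non-compact flows on $O(-k)$, $k\geq3$, studied there. We do not prove this. A possible route is to remove the closeness assumption and (\ref{end}) from Theorem \ref{thm-rigid}.

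\section*{Appendix A}

We check that the Ricci flow on $M_k$ preserves radial metrics. This is known (see \cite[Section 1]{FT26}), but it does not follow from symmetry alone, since $\hat M$ need not be homogeneous.

Let $g_0$ be radial. Let $\mathcal V$ be the space of smooth tensors $h_0\,ds^2+h_1a^2\sigma^2+h_2b^2\hat g$ with $h_i=h_i(s)$. For a metric in $\mathcal V$, the Ricci tensor lies in $\mathcal V$ and the DeTurck vector field with respect to $g_0$ is radial. So the Ricci-DeTurck operator $\mathcal F$ maps metrics in $\mathcal V$ into $\mathcal V$.

Let $g(t)$ be the Ricci-DeTurck flow starting from $g_0$. It is invariant under the circle action. Let $\bar g(t)$ be its $L^2(g_0)$-orthogonal projection onto $\mathcal V$. This projection averages $g(e_0,e_0)$, $g(e_1,e_1)$ and the horizontal trace of $g$ over the level sets of $s$. The tensor $\bar g$ is a smooth metric: its fiber part is obtained by restricting $g$ to the fiber spheres, symmetrizing under a reflection, and averaging over $\hat M$.

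Put $h=g-\bar g$. Then $h$ is orthogonal to $\mathcal V$, and
\[
\mathcal F(g)-\mathcal F(\bar g)=g^{ij}\nabla_i\nabla_jh+O(|h|+|\nabla h|).
\]
Hence, with norms and integrals taken with respect to $g_0$,
\[
\frac12\frac d{dt}\int|h|^2=\int\ip h{\mathcal F(g)-\mathcal F(\bar g)}\le C\int|h|^2 .
\]
So $h=0$. The DeTurck diffeomorphisms are then radial, and the Ricci flow is radial for a short time. Repeating the argument shows that it is radial for as long as it exists.

\end{document}
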